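\documentclass[11pt,a4paper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Geo}{\mathsf{Geo}}

\begin{document}

\begin{center}
{\Large\bfseries The growth rate of every infinite Coxeter group\\ is a Perron number}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\em Abstract.}
We prove that the word growth rate of any infinite Coxeter group, with respect to its standard generators, is a Perron number. In particular, this holds for cocompact hyperbolic reflection groups in all dimensions, as conjectured by Kellerhals and Perren. For every Coxeter group of exponential growth we show that the geodesic growth rate is a Perron number too, and that its least possible value is attained by the $(2,3,7)$ triangle group. We also determine exactly when the two growth rates coincide.

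\section{Introduction}\label{sec:intro}

Let $G$ be a Coxeter group of finite rank $n$, given by
\[
G=\langle\, S \mid (st)^{m_{st}}=1,\ s,t\in S\,\rangle ,
\]
where $m_{ss}=1$ and $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for $s\neq t$. The diagram of $G$ has vertex set $S$, with an edge labelled $m_{st}$ whenever $m_{st}\geq3$. The group is the direct product of its irreducible components, which correspond to the connected components of the diagram. We call $G$ \emph{indefinite} if it is irreducible, infinite and not affine. A Coxeter group has exponential growth exactly when one of its components is indefinite \cite{Harpe}.

Write $\ell$ for the word length with respect to $S$. Let $w_k$ count the elements of length $k$, and let $g_k$ count the reduced words of length $k$, that is, the geodesics of length $k$ that start at the identity $e$ in the Cayley graph. The \emph{word} and \emph{geodesic growth series} are
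\[
\omega_G(q)=\sum_{k\geq0}w_kq^k,\qquad \gamma_G(q)=\sum_{k\geq0}g_kq^k,
\]
and the corresponding \emph{growth rates} are $\omega(G)=\lim w_k^{1/k}$ and $\gamma(G)=\lim g_k^{1/k}$. Both sequences are submultiplicative, so the limits exist and
\begin{equation}\label{eq:fekete}
w_k\geq\omega(G)^k,\qquad g_k\geq\gamma(G)^k .
\end{equation}
Brink and Howlett \cite{BH} showed that the shortlex normal forms and the reduced words are regular languages. Hence each growth rate is the spectral radius of a non-negative integer matrix, and in particular an algebraic integer.

A \emph{Perron number} is a real algebraic integer $\tau\geq1$ whose other Galois conjugates all have modulus less than $\tau$ \cite{Lind}. The word growth rate of a reflection group of finite covolume in $\mathbb H^2$ or $\mathbb H^3$ is such a number, by work of Floyd, Parry and Yukita \cite{Floyd,Parry,Yukita}. Kellerhals and Perren \cite{KePe} made a conjecture about the poles of $\omega_G$ for cocompact groups in $\mathbb H^d$. It is usually quoted as the assertion that $\omega(G)$ is a Perron number in every dimension.

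Kolpakov and Talambutsa proved the Perron property of both growth rates for right-angled groups \cite{KT1}. They then proved it for \emph{$\infty$--spanned} groups \cite{KT2}, those of rank at least $3$ whose diagram has a spanning tree with all labels $\infty$, and for this class they obtained the bounds $\omega(G)\geq(1+\sqrt5)/2$ and $\gamma(G)\geq1.769\ldots$ Bredon and Yukita \cite{BY} treated the word growth of many groups with $2$--dimensional Davis complex. It is remarked in \cite{KT2} that no Coxeter group with a non-Perron word growth rate is known. Our main result shows that no infinite one exists.

\begin{theorem}\label{thm:Perron}
Let $G$ be an infinite Coxeter group. Then $\omega(G)$ and $\gamma(G)^2$ are Perron numbers. If $G$ has exponential growth, then $\gamma(G)$ is itself a Perron number, and $\gamma(G)\geq\gamma_*$, where $\gamma_*\approx1.487$ is the geodesic growth rate of the $(2,3,7)$ triangle group. Equality holds only for the products of that group with finite Coxeter groups.
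\end{theorem}

The square cannot be dropped in general, since $\gamma(\widetilde A_2)=\sqrt2$ is not a Perron number, cf.\ \cite{KT1}. The sharp lower bound for the word growth rate in the exponential case is due to Terragni \cite{Terragni}: it is $\omega(E_{10})=1.138\ldots$

As in \cite{KT1,KT2}, we apply Perron--Frobenius theory to the Brink--Howlett automaton. For $\infty$--spanned groups the automaton is strongly connected once the start state is removed. This fails in general, and we show instead that there is one terminal component, which is aperiodic and grows faster than the rest. Powers of a Coxeter element take over the role of the $\infty$--edges. Group elements are counted by putting weights on the geodesic automaton, so that one argument handles both growth rates.

Strong connectivity of the recurrent part of the cone type automaton was proved for Fuchsian Coxeter groups in \cite{GMP}. Our Barrier and Gap lemmas are modelled on Yang's work on contracting elements \cite{Yang}; for such elements in Coxeter groups see \cite{CF,CG}. That theory bounds $w_k/\omega(G)^k$ above and below. It leaves open whether this ratio oscillates, which is what we have to exclude.

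We use the following form of Perron--Frobenius theory, cf.\ \cite[Chapter 4]{LM}. Let $M$ be a non-negative matrix with spectral radius $\rho(M)$. Suppose that its directed graph is strongly connected, and let the \emph{period} $p$ be the greatest common divisor of the lengths of closed walks. Then $\rho(M)$ is a simple eigenvalue with a positive eigenvector, and no other eigenvalue has a non-negative eigenvector. The eigenvalues of modulus $\rho(M)$ are the products of $\rho(M)$ with the $p$--th roots of unity. Decreasing a positive entry strictly decreases $\rho(M)$. If $p=1$, the matrix is called \emph{primitive}. For an arbitrary non-negative $M$, passing to irreducible diagonal blocks gives the following. If every index is accessible from $i$, then the series $\sum_k q^k\sum_j(M^k)_{ij}$ has radius of convergence $1/\rho(M)$, and it diverges at that point when $\rho(M)>0$.

The same analysis gives the average number of geodesics leading to an element of length $k$. The next statement extends \cite[Theorem 1.2]{KT2} from $\infty$--spanned groups to arbitrary ones.

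\begin{theorem}\label{thm:geodesic}
If $G$ is indefinite, then there are $\nu_1,\nu_2>0$ and $0<\kappa<1$ such that
\[
w_k=\nu_1\,\omega(G)^k\,(1+O(\kappa^k)),\qquad g_k=\nu_2\,\gamma(G)^k\,(1+O(\kappa^k)).
\]
Any infinite Coxeter group satisfies $\gamma(G)>\omega(G)$, unless it has exactly one infinite component and this component is a free product $C_2*\dots*C_2$. In the latter case $\gamma(G)=\omega(G)$.
\end{theorem}

Section~\ref{sec:automaton} describes the automaton and establishes its properties. The two theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:geom} returns to hyperbolic reflection groups.

\section{The Brink--Howlett automaton and its terminal component}\label{sec:automaton}

\subsection{Roots and the automaton}

The standard facts in this subsection can be found in \cite[Chapters 1--4]{BB} and \cite{Humphreys}. Let $V$ be the real vector space with basis $\{\alpha_s\}_{s\in S}$ and bilinear form $(\alpha_s|\alpha_t)=-\cos(\pi/m_{st})$. The group acts on $V$ by $sv=v-2(v|\alpha_s)\alpha_s$. We write $v[s]$ for the coordinates of $v$ and put $\|v\|=\sum_s|v[s]|$. A \emph{root} is a vector $x\alpha_s$ with $x\in G$. Its coordinates are all non-negative or all non-positive, and $\Phi^+$ denotes the set of positive roots. Every root has $\|\beta\|\geq1$, because $1=(\beta|\beta)\leq\|\beta\|^2$. Put
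\[
\Inv(x)=\{\beta\in\Phi^+ : x\beta<0\},\qquad N(x)=\Inv(x^{-1}).
\]
A product $x_1\cdots x_j$ is \emph{reduced} if its length is $\ell(x_1)+\dots+\ell(x_j)$. We write $x\leq y$ if $y=xx'$ is reduced for some $x'$. A generator $s$ is a \emph{descent} of $x$ if $\ell(xs)<\ell(x)$. The descents of any element generate a finite group. We also need the following.
\begin{itemize}
\item[(R1)] $\ell(xy)=\ell(x)+\ell(y)-2\,|\Inv(x)\cap N(y)|$. If $xy$ is reduced, then $\Inv(xy)=\Inv(y)\sqcup y^{-1}\Inv(x)$. Moreover, $x\leq y$ if and only if $N(x)\subseteq N(y)$.
\item[(R2)] If $r$ is the reflection in $\beta\in\Phi^+$, then $\ell(xr)>\ell(x)$ if and only if $x\beta>0$.
\item[(R3)] If $\beta,\beta'\in\Inv(x)$, then $(\beta|\beta')>-1$. Indeed, otherwise infinitely many roots would be non-negative combinations of $\beta$ and $\beta'$, whereas $\Inv(x)$ is finite.
\end{itemize}

The set $\Sigma$ of \emph{small roots} is the smallest set that contains all $\alpha_s$, and contains $s\beta$ whenever $\beta\in\Sigma$ and $-1<(\beta|\alpha_s)<0$. By the theorem of Brink and Howlett, $\Sigma$ is finite. Moreover, the sets $D(x)=\Inv(x)\cap\Sigma$ satisfy
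\begin{equation}\label{eq:transition}
D(xs)=\{\alpha_s\}\cup\big(sD(x)\cap\Sigma\big)\qquad\text{if }\alpha_s\notin D(x),
\end{equation}
see \cite{BH} and \cite[\S\S4.7--4.8]{BB}. The automaton $\Geo$ has the sets $D(x)$ as states, $D(e)=\emptyset$ as start state, and a transition $D(x)\to D(xs)$ labelled $s$ whenever $\alpha_s\notin D(x)$. Thus a reduced word for $y$ can be read from $D(x)$ exactly when $xy$ is reduced, and it then leads to $D(xy)$.

Let $A$ be the adjacency matrix of $\Geo$. For a state $D\neq\emptyset$, let $d(D)$ be the number of simple roots in $D$, so that $d(D(x))$ is the number of descents of $x$. Give each transition into $D$ the weight $1/d(D)$, and let $B$ be the weighted adjacency matrix. The weight of a reduced word is the product of the weights along its path from $\emptyset$.

The weights of the reduced words for a given element $x$ add up to $1$. This follows by induction on $\ell(x)$: if we sort the words by their last letter, each descent contributes $1/d(D(x))$. Consequently
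\begin{equation}\label{eq:count}
g_k=\sum_D(A^k)_{\emptyset,D},\qquad w_k=\sum_D(B^k)_{\emptyset,D},
\end{equation}
and so $\rho(A)=\gamma(G)$ and $\rho(B)=\omega(G)$.

\subsection{Auxiliary lemmas}

Throughout this subsection $G$ is indefinite. We note that
\begin{equation}\label{eq:radical}
\text{no non-zero vector with non-negative coordinates is orthogonal to all of }V.
\end{equation}
Indeed, let $\Gamma$ be the Gram matrix of the simple roots. Such a vector would be a non-negative eigenvector of the irreducible non-negative matrix $I-\Gamma$, with eigenvalue $1$. Then $\Gamma$ would be positive semidefinite and singular, and $G$ would be affine.

Fix a Coxeter element $c$, that is, the product of all generators in some order. Speyer \cite{Speyer} proved that in every infinite irreducible Coxeter group $\ell(c^k)=kn$ for all $k\geq0$. Our first lemma rests on a familiar property of the Demazure product.

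\begin{lemma}[Merging lemma]\label{lem:merging}
For every $x\in G$ there is $f\in G$ such that $xfc^k$ is reduced for all $k\geq0$.
\end{lemma}
\begin{proof}
Starting from $x_0=x$, multiply on the right by the letters of $ccc\cdots$ one at a time, but skip each letter that is a descent of the current element. Let $x_j$ be the result after $j$ letters have been considered, and let $y_j$ be the product of the first $j$ letters. We claim that $x_j=a_jy_j$ is reduced for some $a_j$, whose length equals $\ell(x)$ minus the number of skips so far.

If the next letter $s$ is used, take $a_{j+1}=a_j$. If it is skipped, the exchange property deletes a letter from $a_jy_j$. This letter is not in $y_j$, since $y_js$ is reduced. So $x_js=a_{j+1}y_j$ with $\ell(a_{j+1})=\ell(a_j)-1$, and $x_{j+1}=x_j=a_{j+1}y_{j+1}$ is reduced. This proves the claim.

Hence there are at most $\ell(x)$ skips. Take $f=x^{-1}x_j$, where $j$ is a multiple of $n$ beyond the last skip.
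\end{proof}

\begin{lemma}[Escape lemma]\label{lem:escape}
For every $R$ there is $k_0$ with the following property. If $k\geq k_0$, the product $xc^k$ is reduced and $\beta\in\Inv(x)$, then every coordinate of $c^{-k}\beta$ is at least $R$.
\end{lemma}
\begin{proof}
First consider one step: let $ys$ be reduced and $\mu\in\Inv(y)$. Then $s\mu$ and $\alpha_s$ both lie in $\Inv(ys)$, so $(\mu|\alpha_s)<1$ by (R3). The generator $s$ changes only the $s$--coordinate, and therefore
\begin{equation}\label{eq:step}
(s\mu)[s]>\mu[s]-2 .
\end{equation}
If $t$ is a neighbour of $s$ in the diagram, then $(s\mu)[s]+\mu[s]=\sum_{u\neq s}2\cos(\pi/m_{su})\,\mu[u]\geq\mu[t]$. Adding this to \eqref{eq:step} gives
\begin{equation}\label{eq:spread}
(s\mu)[s]>\mu[t]/2-1 .
\end{equation}

Each generator occurs once in $c$, so a vector fixed by $c$ is fixed by every generator, and is thus orthogonal to $V$. By \eqref{eq:radical} and compactness, there is $\varepsilon>0$ such that $\|v-c^{-1}v\|\geq\varepsilon\|v\|$ for all non-negative $v$.

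The roots $\beta_j=c^{-j}\beta$ are positive for $0\leq j\leq k$. Put $h_j=\|\beta_j\|\geq1$ and $m=k-n$. For $0\leq i<m$, the choice $v=\beta_i+\dots+\beta_{m-1}$ yields
\[
h_i+h_m\geq\varepsilon(h_i+\dots+h_{m-1})\geq\varepsilon(m-i).
\]
Substituting $h_i\geq\varepsilon(m-i)-h_m$ into the first inequality with $i=0$, we get $h_0+h_m\geq\varepsilon^2m^2/2-\varepsilon mh_m$. On the other hand, $h_0\leq h_m+2nm$ by \eqref{eq:step}. Thus
\[
h_m\geq\frac{\varepsilon^2m^2/2-2nm}{2+\varepsilon m},
\]
which tends to infinity with $k$, uniformly in $x$ and $\beta$.

Some coordinate of $\beta_m$ is at least $h_m/n$. By \eqref{eq:step} and \eqref{eq:spread}, if $\beta_j[t]\geq h$, then $\beta_{j+1}[s]\geq h/2-2$ for $s=t$ and for all neighbours $s$ of $t$. The diagram is connected, so after $n$ such rounds every coordinate of $\beta_k$ is at least $2^{-n}h_m/n-4$.
\end{proof}

Apply Escape lemma with $R$ larger than all coordinates of small roots, and set $z=c^{k_0}$, where $k_0\geq1$.

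\begin{lemma}[Reset lemma]\label{lem:reset}
\textup{(i)} If $xz$ is reduced, then $D(xz)=D(z)$. If in addition $zy$ is reduced, then so is $xzy$.

\textup{(ii)} There is a constant $K$ such that, for all $x,y\in G$, the product $xfy$ is reduced for some $f$ with $\ell(f)\leq K$.
\end{lemma}
\begin{proof}
(i) We have $\Inv(xz)=\Inv(z)\sqcup z^{-1}\Inv(x)$, and the second set contains no small root. So $D(xz)=D(z)$, and a reduced word for $y$ can be read from this state.

(ii) Apply Merging lemma to $x$ and $c$, and also to $y^{-1}$ and the Coxeter element $c^{-1}$. This gives $f'$ and $f''$ such that $xf'z$ and $zf''y$ are reduced. They can be chosen to depend only on the states $D(x)$ and $D(y^{-1})$, respectively, so their lengths are bounded. By (i), $f=f'zf''$ is as required.
\end{proof}

Let $\C$ be the set of states accessible from $D(z)$. By Merging and Reset lemmas, $D(z)$ is accessible from every state. Hence $\C$ is strongly connected, and no transition leaves it. We call $x$ \emph{settled} if $D(x)\in\C$. In particular, if $az$ is reduced and $az\leq x$, then $x$ is settled.

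The next lemma says that the cone $\{y: x\leq y\}$ always contains a half-space. It is akin to the results on sectors in cube complexes in \cite{CS}.

\begin{lemma}[Half-space lemma]\label{lem:halfspace}
For every $x\in G$ there is $\theta\in\Phi^+$ such that $\theta\in N(y)$ implies $x\leq y$.
\end{lemma}
\begin{proof}
Let $J\subseteq S$ be minimal with $\langle J\rangle$ infinite. The diagram of $J$ is connected, and its Gram matrix $\Gamma_J$ is not positive definite. So the positive eigenvector of $I-\Gamma_J$ has eigenvalue at least $1$. It defines a non-negative vector $\xi$ with support $J$ such that $(\xi|\alpha_t)\leq0$ for $t\in J$, and clearly also for $t\notin J$. By \eqref{eq:radical}, $\eta=-(\xi|\alpha_{t_0})$ is positive for some $t_0\in S$.

Fix $s\in J$, put $J'=J\setminus\{s\}$, and let $L$ be the maximal length in the finite group $\langle J'\rangle$. Take $f$ from Merging lemma, a large number $R$, and $k=k_0(R)$ from Escape lemma. Let $a$ be the longest element of the coset $xfc^k\langle J'\rangle$. Then $a=xfc^kf'$ is reduced for some $f'$ with $\ell(f')\leq L$. All $t\in J'$ are descents of $a$. As $\langle J\rangle$ is infinite, $s$ is not a descent, and so $\theta=a\alpha_s$ is positive.

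Let $\beta\in N(x)$ and $\mu=-a^{-1}\beta\in\Inv(a)$. Escape lemma, applied to $-(xf)^{-1}\beta\in\Inv(xf)$, together with \eqref{eq:step} gives $\mu[t_0]\geq R-2L$. Hence $(\mu|\xi)\leq-\eta(R-2L)$. By (R3) we have $(\mu|\alpha_t)>-1$ for $t\in J'$, and therefore
\[
\xi[s]\,(\mu|\alpha_s)\leq-\eta(R-2L)+\|\xi\| .
\]
For large $R$ this gives $(\mu|\alpha_s)\leq-1$, simultaneously for all $\beta\in N(x)$.

Now suppose that $\theta\in N(y)$, that is, $\alpha_s\in\Inv(y^{-1}a)$. By (R3), $\mu\notin\Inv(y^{-1}a)$, which means that $y^{-1}\beta<0$. Thus $N(x)\subseteq N(y)$.
\end{proof}

\begin{lemma}[Barrier lemma]\label{lem:barrier}
There is an element $r\geq z$ with the following property. If $y=arb$ is reduced, $y'\leq y$ and $\ell(y')\geq\ell(a)+\ell(r)$, then $az\leq y'$. In particular, $y'$ is settled.
\end{lemma}
\begin{proof}
Let $\theta$ be given by Half-space lemma for $x=z$, and let $r$ be the reflection in $\theta$. Since $\theta\in N(r)$, we have $z\leq r$. The products $ar$ and $b^{-1}r=(rb)^{-1}$ are reduced, and hence so are $az$ and $b^{-1}z$.

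Put $p=a^{-1}y'$. As $r\theta=-\theta$, the root $\theta$ lies in $N(p)$ or in $N(rp)$. In the second case $rp=zp'$ is reduced for some $p'$. By Reset lemma, $y^{-1}y'=b^{-1}zp'$ is then reduced, so its length exceeds $\ell(b)$. This contradicts $\ell(y^{-1}y')=\ell(y)-\ell(y')\leq\ell(b)$. Hence $\theta\in N(p)$, so $p=zp'$ is reduced for some $p'$, and $y'=azp'$ is reduced by Reset lemma.
\end{proof}

Let $A_1,B_1$ be the restrictions of $A,B$ to $\C$, and let $A_0,B_0$ be their restrictions to the other states.

\begin{lemma}[Gap lemma]\label{lem:gap}
We have $\rho(B_0)<\omega(G)$ and $\rho(A_0)<\gamma(G)$.
\end{lemma}
\begin{proof}
Let $U(q)=\sum q^{\ell(x)}$, where the sum runs over the unsettled elements. Paths do not leave $\C$, so $U(q)=\sum_kq^k\sum_D(B_0^k)_{\emptyset,D}$, and every state outside $\C$ is accessible from $\emptyset$ without entering $\C$. It therefore suffices to show that $U(1/\omega(G))$ is finite.

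Consider pairs $(x,b)$ with $x$ unsettled and $b\in G$ arbitrary. Using Reset lemma~(ii) twice, assign to each pair a reduced product
\[
y=xf_1rf_2b,\qquad \ell(f_1),\ \ell(f_2)\leq K .
\]
Put $L=2K+\ell(r)$. We claim that the number of pairs giving the same $y$ is bounded by a constant $C$.

Suppose that $(x,b)$ and $(x',b')$ both give $y$. If $\ell(x')\geq\ell(x)+L$, then Barrier lemma with $a=xf_1$ shows that $x'$ is settled, which is false. By symmetry,
\begin{equation}\label{eq:close}
|\ell(x)-\ell(x')|<L .
\end{equation}
Keep $(x,b)$ fixed, and choose $y'\leq y$ of length $\min\{\ell(y),\ell(x)+2L\}$. Barrier lemma, applied to $y=(x'f_1')\,r\,(f_2'b')$, gives $x'\leq y'$. So $x'$ lies within distance $3L$ of $y'$. There are thus boundedly many choices of $x',f_1',f_2'$, and they determine $b'$. The claim follows.

For $0<q<1/\omega(G)\leq1$ we obtain
\[
q^L\,U(q)\,\omega_G(q)\leq C\,\omega_G(q)<\infty .
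\]
Hence $U(q)\leq Cq^{-L}$, and $U(1/\omega(G))$ is finite.

For $A_0$, use pairs of reduced words in place of pairs of elements, with fixed reduced words for $f_1,r,f_2$. The bound on the multiplicity now follows at once from \eqref{eq:close}, because a prefix of a word is determined by its length. The same computation with $\gamma_G$ finishes the proof.
\end{proof}

\begin{lemma}[Aperiodicity lemma]\label{lem:aperiodic}
There are two closed walks in $\C$ whose lengths differ by $1$.
\end{lemma}
\begin{proof}
We first find three positive roots such that no set $N(y)$ contains two of them. This is known \cite{CR}, and here it follows from Half-space lemma. If $m_{st}=\infty$ for all $s\neq t$, then $n\geq3$ and any three simple roots will do. Otherwise let $P=\langle s,t\rangle$ be a finite dihedral group, and let $\theta$ be the root that Half-space lemma assigns to its longest element. Each element of $H=\{y:y^{-1}\theta<0\}$ is the longest one in its coset $Py$. So the sets $pH=\{y:y^{-1}p\theta<0\}$, for $p\in P$, are pairwise disjoint. There are at least four of them, and at most one contains $e$. Hence three of the roots $p\theta$ are positive, and they have the required property.

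The sets $N(c^k)$ increase with $k\geq0$, as do the sets $N(c^{-k})$. Thus $\Psi=\bigcup_{k\in\mathbb Z}N(c^k)$ contains at most two of our three roots, and $\Psi\neq\Phi^+$. Take a shortest element $y$ with $N(y)\not\subseteq\Psi$, and write it as a reduced product $xs$ with $s\in S$. Then $N(x)\subseteq\Psi$, while $x\alpha_s\in\Phi^+\setminus\Psi$. For large $k$ put
\[
a=c^kx,\qquad b=x^{-1}c^k .
\]
The sets $N(c^k)$ and $N(c^{-k})$ are disjoint because $c^kc^k$ is reduced, and together they cover $N(x)$. By (R1),
\begin{align*}
\ell(a)&=kn+\ell(x)-2\,|N(x)\cap N(c^{-k})|,\\
\ell(b)&=kn+\ell(x)-2\,|N(x)\cap N(c^{k})| .
\end{align*}
So $\ell(a)+\ell(b)=2kn$, and $ab=c^{2k}$ is reduced. The two intersections stabilise as $k$ grows. Hence, for large $k$, the products $a=za'$ and $b=b'z$ are reduced, where $a'=c^{k-k_0}x$ and $b'=x^{-1}c^{k-k_0}$.

Since $x\alpha_s\notin\Psi$, both $a\alpha_s$ and $b^{-1}\alpha_s$ are positive. Now $asb=(ab)(b^{-1}sb)$, and $ab$ sends the positive root $b^{-1}\alpha_s$ to the positive root $a\alpha_s$. By (R2), $\ell(asb)>\ell(ab)$, so $asb$ is reduced as well.

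We have found two reduced products $za'b'z$ and $za'sb'z$. By Reset lemma, reduced words for $a'b'z$ and $a'sb'z$ label closed walks at $D(z)$.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

We treat indefinite groups first, then affine groups, then products. The lower bound for $\gamma(G)$ is proved last.

\paragraph{Indefinite groups.}
The matrix $B$ is block triangular, with diagonal blocks $B_0$ and $B_1$. By Gap lemma, $\rho(B_1)=\omega(G)>\rho(B_0)$. By Aperiodicity lemma, $B_1$ is primitive. Hence $\omega(G)$ is a simple eigenvalue of $B$, and all other eigenvalues have smaller modulus. The entries of $B$ are rational, so every Galois conjugate of $\omega(G)$ is an eigenvalue. Since $\omega(G)$ is an algebraic integer, it is a Perron number.

By \eqref{eq:count} we also get $w_k=\omega(G)^k(\nu_1+O(\kappa^k))$ for some $\kappa<1$, and $\nu_1\geq1$ by \eqref{eq:fekete}. The same reasoning applies to $A$, $\gamma(G)$ and $g_k$.

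Suppose that $m_{st}<\infty$ for some $s\neq t$, and let $y$ be the longest element of $\langle s,t\rangle$. Reset lemma~(ii) gives a reduced product $zfy$, which is settled and has at least two descents. So some transition inside $\C$ has weight less than $1$, and
\[
\omega(G)=\rho(B_1)<\rho(A_1)=\gamma(G).
\]
If there is no such pair $s,t$, then $G$ is a free product of copies of $C_2$, and $g_k=w_k$.

\paragraph{Irreducible affine groups.}
Here $\omega(G)=1$. We show that $\gamma(G)^2$ is a Perron number, and that $\gamma(G)>1$ if $n\geq3$. For $n=2$ we have $G=C_2*C_2$ and $\gamma(G)=1$. The graph $\Theta$ below appears in Lam's work \cite{Lam}.

Realise $G$ as an affine Weyl group, whose translation lattice $\Lambda$ is the coroot lattice. Reduced words correspond to minimal galleries of alcoves issuing from the base alcove. A Weyl chamber $X$ of directions determines a positive side of every wall. Call a gallery $X$--positive if all its wall crossings go towards the positive side. Such a gallery is minimal. Conversely, a minimal gallery is $X$--positive if $X$ contains a vector joining an interior point of its first alcove to an interior point of its last one.

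Let $\Theta$ be the finite directed graph of alcoves and $X$--positive crossings, taken modulo $\Lambda$. Up to isomorphism, it does not depend on $X$. It is strongly connected, since any alcove can be translated far in the direction $X$. Hence $\gamma(G)$ is the spectral radius of $\Theta$.

For $\lambda\in\Lambda\cap X$, a minimal gallery from the base alcove to its translate by $\lambda$ gives a closed walk in $\Theta$. Its length is $\sum\langle\lambda,\alpha\rangle$, where $\alpha$ runs over the roots of the finite Weyl group that are positive on $X$. If $\lambda$ is deep in $X$, then adding a simple coroot to $\lambda$ increases this length by $2$. So the period of $\Theta$ divides $2$, and the only possible eigenvalues of maximal modulus are $\pm\gamma(G)$. Thus $\gamma(G)^2$ is a Perron number.

If $n\geq3$, then $\Lambda$ has rank at least $2$, so two distinct elements of $\Lambda\cap X$ give the same length. We get two distinct closed walks of equal length at one vertex, whence $\gamma(G)>1$.

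\paragraph{Products.}
Let $G_1,\dots,G_j$ be the infinite components of $G$, and put $\gamma_i=\gamma(G_i)$. The word growth series is multiplicative under direct products, so $\omega(G)=\max_i\omega(G_i)$. This is a Perron number.

The reduced words of $G$ are the shuffles of reduced words of its components. The counts for $G_i$ lie between $\gamma_i^k$ and $C_\varepsilon(\gamma_i+\varepsilon)^k$, and finite components have only finitely many reduced words. By the multinomial theorem,
\begin{equation}\label{eq:sum}
\gamma(G)=\gamma_1+\dots+\gamma_j .
\end{equation}
Let $\sigma$ be an automorphism of $\overline{\mathbb Q}$. Then $|\sigma\gamma_i|\leq\gamma_i$ for all $i$, so $|\sigma\gamma(G)|\leq\gamma(G)$. Equality forces $\sigma\gamma_i=\zeta\gamma_i$ for all $i$, with a common $\zeta$ of modulus $1$. Since $\gamma_1^2$ is a Perron number, $\zeta=\pm1$, and thus $\gamma(G)^2$ is a Perron number. If some $G_i$ is indefinite, then $\zeta=1$, and $\gamma(G)$ is a Perron number.

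Finally, if $j\geq2$, then $\gamma(G)>\max_i\gamma_i\geq\omega(G)$, while the case $j=1$ is covered above. This proves Theorem~\ref{thm:geodesic}, and all of Theorem~\ref{thm:Perron} except the lower bound. \qed

\paragraph{The lower bound.}
By \eqref{eq:sum} we may assume that $G$ is indefinite. Write $G'\preceq G$ if the generators of $G'$ can be identified with a subset of $S$ so that $m'_{st}\leq m_{st}$. Then every reduced word of $G'$ is reduced in $G$, as in Terragni's proof of \cite[Theorem A]{Terragni}. Indeed, a $G$--braid move that applies to a $G'$--reduced word must be a $G'$--braid move. So such moves never produce a factor $ss$, and Tits' solution of the word problem applies. In particular, $\gamma(G')\leq\gamma(G)$.

If $n=3$, then $G$ is a hyperbolic triangle group, and it dominates one of the triangle groups $(2,3,7)$, $(2,4,5)$, $(3,3,4)$. If $n\geq4$, there are three possibilities: the diagram is a tree, or it contains a cycle of length $m\geq4$, or it contains a triangle. In the second case $G\succeq\widetilde A_{m-1}$. In the third case $G\succeq T$, where the diagram of $T$ is a triangle with one pendant edge and all labels $3$. We show that $\gamma\geq3/2$ in all these cases except $(2,3,7)$, and that $\gamma_*<3/2$.

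\smallskip
\emph{Trees with $n\geq4$.} Split $S$ into two sets of pairwise commuting generators, of sizes $n_1$ and $n_2$. Let $c$ be the product of the first set followed by the second. Since all powers of $c$ are reduced, $\gamma(G)^n\geq n_1!\,n_2!$. This exceeds $(3/2)^n$ unless $n_1=n_2=2$.

In that case the diagram is a path, whose vertices we number $1,2,3,4$ in order. The element $c$ has the five words $1324$, $1342$, $3124$, $3142$, $3412$. Besides their $25$ concatenations, $c^2$ has the word $13214324$. Hence $\gamma(G)^8\geq26>(3/2)^8$.

\smallskip
\emph{The groups $\widetilde A_{m-1}$ with $m\geq4$.} The generators act on $m$--periodic arrangements of the integers by swapping adjacent entries. Colour the entries periodically by $1,\dots,m$, and allow a swap only if the left entry has the smaller colour. No two entries are swapped twice, so all the resulting words are reduced.

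The number of allowed letters is the number of ascents in the cyclic sequence of colours. It is at least $2$, except for the decreasing sequence, where it is $1$. The decreasing sequence is followed by $(1,m-1,\dots,2,m)$, and then by $(m-1,1,m-2,\dots,2,m)$ or $(1,m-1,\dots,3,m,2)$. Each of these has two ascents. So at least two of any three consecutive steps offer a choice, and $\gamma\geq4^{1/3}>3/2$.

\smallskip
\emph{The four remaining groups.} For the triangle groups, take generators $s,t,u$ with $(m_{st},m_{tu},m_{su})$ equal to $(7,3,2)$, $(5,4,2)$ and $(4,3,3)$, respectively. Number the positive roots of $\langle s,t\rangle$ in angular order, from $1=\alpha_s$ to $m_{st}=\alpha_t$. Write $0=\alpha_u$, $\bar\imath=u(i)$ and $\hat0=t(0)$.

For $T$, let $s,t,u$ span the triangle, and let $p$ be joined to $s$. Denote $\alpha_s,\alpha_t,\alpha_u,\alpha_p$ by $1,2,3,4$, and sums of them by juxtaposition.

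The definition of $\Sigma$ gives the following actions on small roots, in cycle notation. A small root missing from a line is sent outside $\Sigma$.
\[
\begin{array}{c|l|l|l}
&(2,3,7)&(2,4,5)&(3,3,4)\\ \hline
s&(0)(2\,7)(3\,6)(4\,5)(\bar2\,\bar7)(\bar3\,\bar6)&(0)(2\,5)(3\,4)(\bar2\,\bar5)&(0\,\bar1)(2\,4)(3)\\
t&(0\,\bar7)(1\,6)(2\,5)(3\,4)(\bar6)&(0\,\hat0)(1\,4)(2\,3)(\bar5)&(0\,\bar4)(1\,3)(2)\\
u&(1)(2\,\bar2)(3\,\bar3)(6\,\bar6)(7\,\bar7)&(\hat0)(1)(2\,\bar2)(5\,\bar5)&(1\,\bar1)(4\,\bar4)
\end{array}
\]
\[
\begin{array}{c|l}
&T\\ \hline
s&(2,12)(3,13)(4,14)(124)(134)\\
t&(1,12)(3,23)(14,124)(4)\\
u&(1,13)(2,23)(14,134)(4)\\
p&(1,14)(12,124)(13,134)(2)(3)(23)
\end{array}
\]

The next table lists some states $D_i$, together with words that can be read from them. Each entry is checked by applying \eqref{eq:transition} letter by letter. The notation $\to j$ means that the words lead to $D_j$; for $(3,3,4)$ and $T$ this is understood up to the symmetry of the diagram. Each $*$ stands independently for $su$ or $us$.
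{\small
\[
\begin{array}{c|l|l}
\hline
(2,3,7)&D_1=\{0,1,2,\bar2,\bar3\}&t{*},\ tstuts\to1;\quad tst{*}tst\to2;\quad tst{*}t{*},\ tststuts\to3\\
&D_2=\{4,5,6,7\}&uts,\ stuts,\ {*}t{*}\to1;\quad {*}tst\to2;\quad st{*}ts\to3\\
&D_3=\{0,1,2,3,\bar2,\bar3\}&t{*},\ tstuts\to1;\quad tst{*}ts\to3\\ \hline
(2,4,5)&D_1=\{4,5,\hat0\}&{*}t\to1;\quad utst\to2;\quad st\to3\\
&D_2=\{3,4,5,\hat0\}&{*}t\to1;\quad utst\to2;\quad stut\to4\\
&D_3=\{2,3,4,5\}&ut{*}t\to2;\quad {*}t\to4\\
&D_4=\{4,5,\hat0,\bar5\}&{*}t\to2;\quad st\to3\\ \hline
(3,3,4)&D_1=\{0,1,\bar1\}&tu,\ tsus,\ tsutu,\ tstus,\ tstut\to1\\ \hline
T&D_1=\{1,13\}&tus\to1;\quad tups,\ tpus,\ ptus\to2;\quad tps,\ pts\to3\\
&D_2=\{1,13,14\}&tus\to1;\quad tups,\ tpus,\ ptus\to2\\
&D_3=\{1,13,14,134\}&tus\to1;\quad tups,\ tpus,\ ptus\to2\\ \hline
\end{array}
\]}%
The four states named $D_1$ are $D(sutsu)$, $D(sut)$, $D(sus)$ and $D(us)$, respectively.

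For each group, let $Q_{ij}(q)$ be the sum of $q^{\text{length}}$ over the listed words from $D_i$ to $D_j$. No word in a line is a prefix of another word in that line, so following the table produces pairwise distinct reduced words. If $Q(2/3)v\geq v$ for a positive vector $v$, then $\gamma_G(2/3)$ diverges, and $\gamma(G)\geq3/2$. This inequality holds for $(2,4,5)$ with $v=(10,9,7,8)$, for $(3,3,4)$ with $v=(1)$, and for $T$ with $v=(3,2,2)$.

For $(2,3,7)$ the list is complete: every sufficiently long word that can be read from $D_i$ begins with one of the words in its line. Since $\C$ is accessible from $D_1$ and $\rho(A_1)=\gamma_*$, the words readable from $D_1$ have growth rate $\gamma_*$. So $1/\gamma_*$ is the least positive root of $\det(I-Q(q))$, where
\[
Q(q)=\begin{pmatrix}2q^3+q^6&2q^8&5q^8\\ q^3+5q^5&2q^5&2q^6\\ 2q^3+q^6&0&2q^7\end{pmatrix}.
\]
For $v=(5,8,4)$ we have $Q(2/3)v<v$ in every coordinate, and hence $\gamma_*<3/2$. Numerically, $1/\gamma_*\approx0.6725$.

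\smallskip
This proves that $\gamma(G)\geq\gamma_*$, and that equality is possible only for the groups $(2,3,m)$ with $m\geq7$. By Reset lemma~(ii), the reduced words of an indefinite group are exactly the labels of paths in $\C$. They therefore form the language of an irreducible sofic shift. For $m\geq8$, the shift of $(2,3,7)$ is a proper subshift of that of $(2,3,m)$, since it omits $(st)^4$. A proper subshift of an irreducible sofic shift has strictly smaller entropy \cite[Corollary 4.4.9]{LM}, so $\gamma(G)>\gamma_*$ for $m\geq8$. Together with \eqref{eq:sum}, this settles the case of equality and completes the proof of Theorem~\ref{thm:Perron}. \qed

\section{Applications to hyperbolic reflection groups}\label{sec:geom}

A Coxeter polytope $P\subset\mathbb H^d$ is a convex polytope with finitely many facets whose dihedral angles are integer submultiples of $\pi$. The reflections in its facets are the standard generators of a Coxeter group $G$. If $G$ is infinite, Theorem~\ref{thm:Perron} shows that $\omega(G)$ is a Perron number. More can be said when $P$ has finite volume.

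\begin{theorem}\label{thm:hyperbolic}
Let $P\subset\mathbb H^d$, $d\geq2$, be a Coxeter polytope of finite volume, with reflection group $G$. Then $\omega(G)$ and $\gamma(G)$ are Perron numbers, and $\gamma(G)>\omega(G)$ unless $P$ is an ideal polygon. The only pole of $\omega_G(q)$ in the disc $|q|\leq1/\omega(G)$ is a simple pole at $1/\omega(G)$. If $P$ is compact, then all poles other than $\omega(G)^{\pm1}$ lie in the open annulus $1/\omega(G)<|q|<\omega(G)$.
\end{theorem}
\begin{proof}
The diagram of a Coxeter polytope of finite volume is connected \cite{Vinberg}. Being a lattice in $\mathrm{Isom}(\mathbb H^d)$, the group $G$ is not virtually abelian. So it is indefinite. Unless $P$ is an ideal polygon, two of its facets meet in $\mathbb H^d$, and then some $m_{st}$ with $s\neq t$ is finite. The first two assertions now follow from Theorems~\ref{thm:Perron} and~\ref{thm:geodesic}. For compact $P$ one has $\omega_G(1/q)=\pm\,\omega_G(q)$ by \cite{CD}, which gives the last assertion.
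\end{proof}

In particular, the theorem covers compact triangles and all Coxeter simplices of dimension at least $3$, whose diagrams have no $\infty$--edges at all.

Theorem~\ref{thm:hyperbolic} proves the Perron assertion of the Kellerhals--Perren conjecture in every dimension. It also gives the annulus for the non-real poles that is predicted in \cite{KePe}, with the smallest positive pole as its inner radius. The original formulation in \cite{KePe} further predicts that there are exactly $\lfloor d/2\rfloor$ poles in the interval $(0,1)$, all of them simple. We do not address that count here.

\begin{thebibliography}{99}\small

\bibitem{BB} A. Bj\"orner, F. Brenti, \emph{Combinatorics of Coxeter groups}, Graduate Texts in Math. 231, Springer, 2005.

\bibitem{BY} N. Bredon, T. Yukita, Coxeter systems with $2$--dimensional Davis complexes, growth rates and Perron numbers, \emph{Algebr. Geom. Topol.} 24 (2024), 1787--1808.

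\bibitem{BH} B. Brink, R. Howlett, A finiteness property and an automatic structure for Coxeter groups, \emph{Math. Ann.} 296 (1993), 179--190.

\bibitem{CF} P.-E. Caprace, K. Fujiwara, Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups, \emph{Geom. Funct. Anal.} 19 (2010), 1296--1319.

\bibitem{CR} P.-E. Caprace, B. R\'emy, Simplicity and superrigidity of twin building lattices, \emph{Invent. Math.} 176 (2009), 169--221.

\bibitem{CS} P.-E. Caprace, M. Sageev, Rank rigidity for CAT(0) cube complexes, \emph{Geom. Funct. Anal.} 21 (2011), 851--891.

\bibitem{CD} R. Charney, M. Davis, Reciprocity of growth functions of Coxeter groups, \emph{Geom. Dedicata} 39 (1991), 373--378.

\bibitem{CG} L. Ciobanu, A. Genevois, Contracting elements and conjugacy growth in Coxeter groups, graph products, and further groups, arXiv:2504.15636.

\bibitem{Floyd} W. Floyd, Growth of planar Coxeter groups, P.V. numbers, and Salem numbers, \emph{Math. Ann.} 293 (1992), 475--483.

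\bibitem{GMP} L. Gilch, S. M\"uller, J. Parkinson, Limit theorems for random walks on Fuchsian buildings and Kac--Moody groups, arXiv:1411.7496.

\bibitem{Harpe} P. de la Harpe, Groupes de Coxeter infinis non affines, \emph{Expo. Math.} 5 (1987), 91--96.

\bibitem{Humphreys} J. Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge Univ. Press, 1990.

\bibitem{KePe} R. Kellerhals, G. Perren, On the growth of cocompact hyperbolic Coxeter groups, \emph{European J. Combin.} 32 (2011), 1299--1316.

\bibitem{KT1} A. Kolpakov, A. Talambutsa, Spherical and geodesic growth rates of right-angled Coxeter and Artin groups are Perron numbers, arXiv:1809.09591.

\bibitem{KT2} A. Kolpakov, A. Talambutsa, Growth rates of Coxeter groups and Perron numbers, arXiv:1912.05608.

\bibitem{Lam} T. Lam, The shape of a random affine Weyl group element and random core partitions, \emph{Ann. Probab.} 43 (2015), 1643--1662.

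\bibitem{Lind} D. Lind, The entropies of topological Markov shifts and a related class of algebraic integers, \emph{Ergodic Theory Dynam. Systems} 4 (1984), 283--300.

\bibitem{LM} D. Lind, B. Marcus, \emph{An introduction to symbolic dynamics and coding}, Cambridge Univ. Press, 1995.

\bibitem{Parry} W. Parry, Growth series of Coxeter groups and Salem numbers, \emph{J. Algebra} 154 (1993), 406--415.

\bibitem{Speyer} D. Speyer, Powers of Coxeter elements in infinite groups are reduced, \emph{Proc. Amer. Math. Soc.} 137 (2009), 1295--1302.

\bibitem{Terragni} T. Terragni, On the growth of a Coxeter group, \emph{Groups Geom. Dyn.} 10 (2016), 601--618.

\bibitem{Vinberg} \`E. Vinberg, Hyperbolic reflection groups, \emph{Russian Math. Surveys} 40 (1985), 31--75.

\bibitem{Yang} W. Yang, Statistically convex-cocompact actions of groups with contracting elements, arXiv:1612.03648.

\bibitem{Yukita} T. Yukita, Growth rates of $3$--dimensional hyperbolic Coxeter groups are Perron numbers, arXiv:1603.04987.

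\end{thebibliography}

\end{document}
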